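# Normal Hilbert models and convergent resonance expansions for homogeneous flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** Faure constructed a Hilbert space in which the geodesic generator of a closed hyperbolic surface is normal up to Jordan blocks, and proposed extending this to other semisimple groups. We do so for every compact quotient of a semisimple group and every non-elliptic semisimple generator. We also prove that, at large times, the correlation of any two real-analytic functions equals a convergent sum over all resonances. For hyperbolic manifolds of any dimension the model is explicit, and we find the exact threshold for convergence.

## 1. Introduction

### 1.1. Known results

Let $X$ generate the geodesic flow of a closed hyperbolic surface, and let $\mathcal P$ be the space of $K$-finite, spectrally finite functions. Faure [F, Theorem 1.1] completes $e^{\tau X}\mathcal P$ to a Hilbert space in which $e^{tX}$ is the tensor product of a damped oscillator and a transverse wave group. The generator is normal apart from Jordan blocks of size two. The completion is abstract: the estimates treat one vector in one irreducible representation at a time. Remark 1.4 of [F] proposes constructing such models for general semisimple groups and non-elliptic generators.

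Beyond surfaces, the best results I know are the following.

- On hyperbolic $(n+1)$-manifolds, Dyatlov, Faure and Guillarmou [DFG] determined the Pollicott–Ruelle resonances outside the exceptional set $-\frac n2-\frac12\mathbb N$, where $\mathbb N=\{0,1,\dots\}$. For surfaces the exceptional points are treated in [FF, GHW1]. For zeta functions at these points see [J].
- The first band of resonances is described in [GHW2, KW, AH] in rank one, and studied in [HWW] in higher rank.
- For $K$-finite vectors in a single representation, Harish-Chandra's expansion converges in the open Weyl chamber [CM]. For smooth vectors one has decay estimates and asymptotic expansions; see for example [R, FF, E].

This paper adds a model for all semisimple groups, and an explicit model in all dimensions that includes the exceptional points. It also gives estimates uniform over all representations, which place the model between concrete function spaces. These estimates strengthen [F] even for surfaces.

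### 1.2. All semisimple groups

Let $G$ be a connected semisimple Lie group with finite centre, and let $\Gamma$ be a cocompact lattice. The Lie algebra $\mathfrak g$ acts on $\Gamma\backslash G$ by left-invariant vector fields. Let $X\in\mathfrak g$ be semisimple and non-elliptic. Choose a Cartan decomposition $\mathfrak g=\mathfrak k\oplus\mathfrak p$ with
$$X=H+Z,\qquad 0\ne H\in\mathfrak p,\quad Z\in\mathfrak k,\quad [H,Z]=0.$$
We do not assume that $H$ is regular.

Let $\Delta$ be minus the sum of the squares of an orthonormal basis of $\mathfrak g$ for the Cartan inner product. Put $\Lambda=(1+\Delta)^{1/2}$. Let $\mathcal P$ be the span of its eigenfunctions, and $\mathcal P^*$ the space of formal eigenfunction series. For $r\in\mathbb R$, let $\mathcal A_r\subset\mathcal P^*$ be the Hilbert space with norm $\|u\|_r=\|e^{r\Lambda}u\|_{L^2}$. Then $\bigcup_{r>0}\mathcal A_r$ is the space of all real-analytic functions [S].

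The centre $\mathcal Z$ of $U(\mathfrak g_{\mathbb C})$ commutes with $\Delta$ and is closed under adjoints. So $\mathcal P$ is an orthogonal sum of spaces $\mathcal P_\chi$ on which $\mathcal Z$ acts by a character $\chi$. Let $\lambda_\chi$ be the least eigenvalue of $\Lambda$ on $\mathcal P_\chi$.

Fix a Cartan subalgebra $\mathfrak h\ni H$ of $\mathfrak g_{\mathbb C}$ and positive roots that are nonnegative on $H$. Let $\varrho$ be their half-sum and $\mathsf W$ the Weyl group. If $\chi$ has Harish-Chandra parameter $\gamma\in\mathfrak h^*$, set
$$q_\chi(s)=\prod_{H'\in\mathsf W\cdot H}\bigl(s+\varrho(H)-\gamma(H')\bigr),\qquad d=|\mathsf W\cdot H|.$$

We will see that $R(s)=(s-H)^{-1}:\mathcal P_\chi\to\mathcal P^*$ continues meromorphically from $\Re s>0$ to $\mathbb C$. Its poles $z$ are the *resonances* of $\chi$. The residue $\Pi_{\chi,z}$ is extended by zero on the other summands. Its range $E_{\chi,z}$ is the space of generalized *resonant states*.

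A *grouping* is a partition, for each $\chi$, of its resonances into finite sets $U$, with a chosen point $z_U\in U$. Put $\Pi_U=\sum_{z\in U}\Pi_{\chi,z}$ and $E_U=\bigoplus_{z\in U}E_{\chi,z}$.

**Theorem A.** *There is a constant $C_0$, independent of $\Gamma$, with the following property. Let $r,\varepsilon\in(0,1]$ and $T=C_0\log(2/r)$. There is a grouping with*
$$\operatorname{diam}U\le\varepsilon_U:=\varepsilon\exp\Bigl(-\frac{|\Re z_U|}2-\frac{r\lambda_\chi}{2d}\Bigr)$$
*for which (a) and (b) hold.*

**(a) Exact expansion.** *For $t\ge T$,*
$$e^{tX}=\sum_{\chi,U}\Bigl(\sum_{z\in U}e^{tz}\sum_{k<d}\frac{t^k}{k!}(H-z)^k\Pi_{\chi,z}\Bigr)e^{tZ}.$$
*The outer sum converges absolutely in the operator norm $\mathcal A_r\to\mathcal A_{-r}$.*

**(b) Uniform model.** *There is a Hilbert space $\mathcal H$ with continuous inclusions*
$$e^{TX}\mathcal A_r\subset\mathcal H\subset\mathcal A_{-r}.$$
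*It is the orthogonal sum of the closures of the $E_U$, and $e^{TX}\mathcal P$ is dense in it. The flow extends to a strongly continuous semigroup on $\mathcal H$ with generator $S+N$. Here $S=\bigoplus(z_U+Z)$ is normal with an orthonormal eigenbasis, $N$ commutes with $S$, and $\|N|_{E_U}\|\le\varepsilon_U$.*

*Moreover:*

**(c) Normality up to Jordan blocks.** *For the grouping into single points, (b) holds with $N^d=0$, except that the first inclusion is asserted only for $e^{TX}\mathcal P$.*

**(d) Oscillator structure.** *Let $-\alpha_1,\dots,-\alpha_b$ be the negative eigenvalues of $\operatorname{ad}H$, with multiplicity. On the space $c_{00}(\mathbb N^b)$ of finitely supported sequences, let $A_\alpha e_{\mathbf k}=(\sum k_i\alpha_i)e_{\mathbf k}$. Put $B_\chi=\bigoplus_{q_\chi(z)=0}E_{\chi,z}$. There is a surjection*
$$c_{00}(\mathbb N^b)\otimes B_\chi\longrightarrow\bigoplus_zE_{\chi,z}$$
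*intertwining $-A_\alpha\otimes1+1\otimes H$ with $H$. Suppose no root of $q_\chi$ has the form $z-\sum k_i\alpha_i$ with $z$ a resonance of $\chi$ and $\mathbf k\neq0$. Then this map is bijective and $q_\chi(H)=0$ on $B_\chi$.*

Part (c) is the analogue of Faure's model. Pulling its norm back by $e^{(T-\tau)X}$ gives such a completion of $e^{\tau X}\mathcal P$ for every $\tau$. The equation $q_\chi(H)=0$ plays the role of the wave equation. In real rank one, taking $Z=0$ and passing to invariants of the compact centralizer of $H$ gives the model for the geodesic flow.

The order $\log(1/r)$ of $T$ is optimal (§4.5). Groups are used in (a) and (b) because the residues of two nearly coincident poles can be large. I do not know whether grouping can always be avoided there.

Generators with a nilpotent part are not treated. Some restriction is necessary: spherical correlations of the horocycle flow tend to zero but not exponentially, so they admit no such expansion.

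### 1.3. Hyperbolic manifolds

Let $\mathcal N$ be a closed connected hyperbolic manifold of dimension $n+1\ge2$. Now $X$ is the geodesic vector field on $S\mathcal N$, and $\mathcal P$ is the span of the eigenfunctions of the Sasaki Laplacian. Expand $u=\sum u_k$ in fibrewise spherical harmonics, and define $\mathcal V_r$ by
$$\|u\|_{\mathcal V_r}^2=\sum_k e^{2rk}\|u_k\|^2_{L^2}.$$
For $r>0$ this requires analyticity in the direction but no regularity in the position.

Let $\mathcal T_m$ be the space of $L^2$ trace-free, divergence-free symmetric $m$-tensors. For $m=0$ we take the functions of mean zero. Fix an orthonormal basis of $\mathcal T=\bigoplus_m\mathcal T_m$ consisting of eigentensors $f\in\mathcal T_m$. For each of them write
$$\nabla^*\nabla f=\Bigl(\frac{n^2}4+m-\nu^2\Bigr)f,\qquad h=m+\frac n2,\qquad z_\ell^\pm=-2\ell-h\pm\nu,$$
with $\nu\in[0,\infty)\cup i[0,\infty)$ and $\ell\in\mathbb N$.

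Let $\mathcal K=\mathbb C\oplus(\ell^2(\mathbb N)\otimes\mathcal T\otimes\mathbb C^2)$, with orthonormal basis $1,e^\pm_{f,\ell}$. Define the normal operator $S$ by $S1=0$ and $Se^\pm_{f,\ell}=z^\pm_\ell e^\pm_{f,\ell}$. With $Ae_\ell=\ell e_\ell$, this means
$$e^{tS}=1\oplus\Bigl(e^{-t(2A+n/2)}\otimes\bigoplus_{m,\pm} e^{-tm}\,e^{\pm it\sqrt{\nabla^*\nabla-m-n^2/4}}\big|_{\mathcal T_m}\Bigr).$$

Let $\mathcal E$ be any set of basis tensors with
$$\mathcal E_0:=\{f:\nu\in\mathbb Z\}\subset\mathcal E\subset\{f:\operatorname{dist}(\nu,\mathbb Z)\le1/8\}.$$
For $f\in\mathcal E$, let $p$ be the integer nearest to $\nu$ and put $Ne^+_{f,\ell+p}=e^-_{f,\ell}$. Let $N$ vanish on all other basis vectors, and set $\mathbf X=S+N$. Then $N^2=0$. When $\mathcal E=\mathcal E_0$, $N$ commutes with $S$.

Call $\mathcal E$ *tame* if for every $\eta>0$ there is $c_\eta>0$ such that $\operatorname{dist}(\nu,\mathbb Z)\ge c_\eta e^{-\eta m}$ for all $f\notin\mathcal E$. Tame sets always exist, for example $\{f:\operatorname{dist}(\nu,\mathbb Z)\le e^{-\sqrt m}/8\}$.

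**Theorem B.** *For each $\mathcal E$ there is an injective linear map $\mathbb T:\sum_{\tau>0}e^{\tau X}\mathcal P\to\mathcal K$ with the following properties for all $r,\tau>0$.*

**(a)** *$\mathbb Te^{tX}=e^{t\mathbf X}\mathbb T$ for $t\ge0$, and $\mathbb T(e^{\tau X}\mathcal P)$ is dense in $\mathcal K$.*

**(b)** *Suppose $\sinh r\,\sinh\tau>1$. Then $\mathbb Te^{\tau X}$ extends to a bounded injection $J_\tau:\mathcal V_r\to\mathcal K$. If $\mathcal E$ is tame, $e^{\tau X}\mathbb T^{-1}$ extends to a bounded injection $I_\tau:\mathcal K\to\mathcal V_{-r}$, and*
$$e^{(t+2\tau)X}=I_\tau\,e^{t\mathbf X}J_\tau\quad\text{on }\mathcal V_r,\qquad t\ge0.\tag{1}$$

**(c)** *If $\sinh r\,\sinh\tau<1$, no bounded operators between these spaces satisfy (1).*

For an oriented surface, $\mathcal T_0$ and the coexact part of $\mathcal T_1$ have the same parameters $\nu$. The rest of $\mathcal T$ consists of the holomorphic and antiholomorphic differentials, for which $\nu=1/2$. Interleaving the progressions of step two turns (a), with $\mathcal E=\mathcal E_0$, into Faure's Theorem 1.1. In this case $\mathcal E_0$ is tame, so (b) and (c) apply to his model operator.

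**Corollary C.** *Counted with algebraic multiplicity, the Pollicott–Ruelle resonances of $\mathcal N$ are $0$ and the numbers $z^\pm_\ell$, with no exceptional set. Each $f$ with $\nu\in\mathbb Z$ contributes one Jordan block of size two at each point $-h-\nu-2\ell$. There are no other nontrivial Jordan blocks.*

For example, if $n$ is even, harmonic one-forms have $\nu=n/2-1$. They give $b_1(\mathcal N)$ Jordan blocks at each of $-n,-n-2,\dots$. A related failure of semisimplicity for two-forms in dimension three appears in [CDDP].

## 2. A uniqueness lemma

**Lemma 1.** *Let $X_U$ be a sequence of bounded operators on Hilbert spaces $F_U$, with disjoint finite spectra. Assume $\|X_U-z_U\|\le C$, where $\Im z_U$ is bounded and $\Re z_U\to-\infty$. Let $\phi_U\in F_U$ and $\psi_U\in F_U^*$ satisfy $\sum e^{a|\Re z_U|}\|\phi_U\|\|\psi_U\|<\infty$ for some $a>0$. If*
$$\sum_U\psi_U(X_U^k\phi_U)=0\quad\text{for all }k\in\mathbb N,$$
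*then every term of these sums vanishes. The same holds for a finite family.*

*Proof.* The function $\sum\psi_U(e^{tX_U}\phi_U)$ is holomorphic on $\Re t>-a$. All its derivatives vanish at $0$, so it is zero. Its Laplace transform $\sum\psi_U((s-X_U)^{-1}\phi_U)$ converges locally uniformly off the union of the spectra. That union is discrete, so the transform vanishes off it. Multiply by $s^k$ and integrate around the spectrum of one $X_U$. ∎

## 3. Proof of Theorem A

In this section, constants $C,c>0$ do not depend on $\Gamma,\chi,r,\varepsilon$.

### 3.1. Derivatives of analytic functions

**Lemma 2.** *The space $\mathcal P_\chi$ is $\mathfrak g$-invariant. For $u\in\mathcal P_\chi$ and $Y_1,\dots,Y_k\in\mathfrak g$ of norm at most one,*
$$\|Y_1\cdots Y_ku\|_{L^2}\le(C/r)^{k+1}\,k!\,e^{-r\lambda_\chi/2}\|u\|_r.$$

*Proof.* We have $\|Yu\|\le|Y|\,\|\Lambda u\|$. Let $P_a$ be the eigenprojections of $\Lambda$, and let $K_i$ be an orthonormal basis of $\mathfrak k$. The element $\Delta+2\sum K_i^2$ is central, and each $K_i$ commutes with $\Delta$. Therefore
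$$(a'^2-a^2)P_{a'}YP_a=-2\sum_i\bigl(K_iP_{a'}[K_i,Y]P_a+P_{a'}[K_i,Y]P_aK_i\bigr).$$
For $M=\sup_{|Y|\le1}\|P_{a'}YP_a\|$ this gives $|a'^2-a^2|M\le C(a+a')M$. So $P_{a'}YP_a=0$ unless $|a-a'|\le C$. This proves invariance.

Split $u$ into pieces $u_a$ with spectrum in $(a-1,a]$, for integers $a\ge\lambda_\chi$. Then
$$\|Y_1\cdots Y_ku_a\|\le(a+Ck)^k\|u_a\|\le(4/r)^kk!\,e^{r(a+Ck)/4}e^{-r(a-1)}\|u\|_r.$$
Sum over $a$. ∎

By duality, $\mathfrak g$ also acts on $\mathcal P^*$.

### 3.2. A uniform resolvent estimate

Write $\mathfrak g=\mathfrak n^-\oplus\mathfrak l\oplus\mathfrak n^+$ according to the sign of $\operatorname{ad}H$. Choose a basis $Y_1,\dots,Y_b$ of $\mathfrak n^-$ with $[H,Y_i]=-\alpha_iY_i$. The Harish-Chandra isomorphism gives a polynomial
$$q(s)=s^d+\sum_{i=1}^d\zeta_is^{d-i},\qquad \zeta_i\in\mathcal Z,\quad \deg\zeta_i\le i,$$
which acts as $q_\chi(s)$ in any module with character $\chi$.

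The next identity is classical; compare [CO]. Its use as a differential equation along the flow follows Ratner, Burger and Edwards [R, B, E].

**Lemma 3.** *We have $q(H)=\sum_iY_iD_i$, where $\deg D_i\le d-1$ and $[H,D_i]=\alpha_iD_i$.*

*Proof.* The element $q(H)$ commutes with $\mathfrak l$. By the Poincaré–Birkhoff–Witt theorem, $q(H)=\omega+\sum Y_iD_i$, with $D_i$ as stated and $\omega$ central in $U(\mathfrak l_{\mathbb C})$.

Consider a highest weight vector, of weight $\lambda$, in a finite-dimensional irreducible module. The $D_i$ kill it. So does $q(H)$, because the parameter is $\gamma=\lambda+\varrho$ and the factor with $H'=H$ vanishes. Thus the Harish-Chandra image of $\omega$ vanishes on a Zariski dense set, and $\omega=0$. ∎

Applying $\zeta_i$ to a lowest eigenfunction in $\mathcal P_\chi$ gives $|\chi(\zeta_i)|\le C\lambda_\chi^i$. Hence all roots of $q_\chi$ have modulus at most $C\lambda_\chi$. Put
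$$\mathsf M=\sum_i\mathbb N\alpha_i,\qquad\Sigma_\chi=\{\xi-\mu:\ q_\chi(\xi)=0,\ \mu\in\mathsf M\}.$$
Then $|\Im z|\le C\lambda_\chi$ on $\Sigma_\chi$, and for $j\ge0$
$$\#\{z\in\Sigma_\chi:\Re z\ge-j\}\le C(j+\lambda_\chi)^b,\qquad\sum_{z\in\Sigma_\chi}e^{-|\Re z|/2}\le C\lambda_\chi^b.\tag{2}$$

**Proposition 4.** *For $u,v\in\mathcal P_\chi$, the function $\langle R(s)u,v\rangle$ is meromorphic on $\mathbb C$. Its poles lie in $\Sigma_\chi\cap\{\Re s\le0\}$ and have order at most $d$. There is $\kappa=(2/r)^C$ such that, whenever $0<\delta\le\min(1,\operatorname{dist}(s,\Sigma_\chi))$,*
$$|\langle R(s)u,v\rangle|\le\kappa^{1+|\Re s|}(1+|s|)^d\,\delta^{-d}e^{-r\lambda_\chi}\|u\|_r\|v\|_r.\tag{3}$$

*Proof.* Let $Q(s,x)=(q(s)-q(x))/(s-x)$. Since $e^{tH}Y_i=e^{-\alpha_it}Y_ie^{tH}$, we have $R(s)Y_i=Y_iR(s+\alpha_i)$. For $\Re s>0$, Lemma 3 gives
$$q_\chi(s)R(s)=Q(s,H)+\sum_iY_iR(s+\alpha_i)D_i .$$

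For a word $I=(i_1,\dots,i_k)$ put $Y_I=Y_{i_1}\cdots Y_{i_k}$ and $D_I=D_{i_k}\cdots D_{i_1}$. Put also $\mu_j=\alpha_{i_1}+\dots+\alpha_{i_j}$, with $\mu_0=0$. Iterating $L$ times gives
$$R(s)=\sum_{k<L}\sum_{|I|=k}\frac{Y_I\,Q(s+\mu_k,H)\,D_I}{\prod_{j=0}^{k}q_\chi(s+\mu_j)}+\sum_{|I|=L}\frac{Y_I\,R(s+\mu_L)\,D_I}{\prod_{j=0}^{L-1}q_\chi(s+\mu_j)}.\tag{4}$$
Let $\alpha=\min\alpha_i$. The right side is meromorphic on $\Re s>-L\alpha$. The $\mu_j$ of a given word are distinct, so the zeros of each denominator have order at most $d$.

To prove (3), take $L=\lceil(|\Re s|+2)/\alpha\rceil$. Then $\|R(s+\mu_L)\|_{L^2\to L^2}\le1$. In a term with $|I|=k$, move $Y_I$ onto $v$. This leaves $k$ derivatives on $v$ and at most $(d-1)(k+1)$ on $u$. By Lemma 2 the numerator is at most
$$(C/r)^{C(k+1)}\,(k!)^d\,(1+|s|)^de^{-r\lambda_\chi}\|u\|_r\|v\|_r .$$

The denominator supplies the same factorial. Indeed, for each root $\xi$, the real parts of the numbers $s+\mu_j-\xi$ are $\alpha$-separated. The smallest of their moduli is at least $\delta$, and the $(i+1)$-st smallest is at least $i\alpha/2$. So the denominator has modulus at least $\delta^dc^{k+1}(k!)^d$. This bound also holds for $k=L$, after decreasing $c$.

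The factorials cancel. There are $b^k$ words of length $k$, and summing over $k\le L$ gives (3). ∎

The identities $(s-H)R(s)=R(s)(s-H)=1$ show that $\Pi_{\chi,z}$ commutes with $H$. They also show that the coefficient of $(s-z)^{-k-1}$ in $R(s)$ is $(H-z)^k\Pi_{\chi,z}$. In particular $(H-z)^d=0$ on $E_{\chi,z}$. Applying polynomials in $H$ now gives $E_U=\Pi_U\mathcal P_\chi$.

### 3.3. Bounds on residues

Put $\kappa_1=e^{d+1}\kappa$. We construct a grouping such that, for all $k\ge0$,
$$\|(H-z_U)^k\Pi_U\|_{\mathcal A_r\to\mathcal A_{-r}}\le C'\kappa_1^{|\Re z_U|}e^{-r\lambda_\chi/4}(\varepsilon_U/2)^k.\tag{5}$$
Here $C'$ may depend on $r$ and $\varepsilon$, but not on $\chi,U,k$.

Around each $z\in\Sigma_\chi$ draw the open disc of radius
$$\eta_z=c\,\varepsilon\lambda_\chi^{-b}\exp\bigl(-|\Re z|-r\lambda_\chi/(2d)\bigr).$$
Group together the resonances that lie in one connected component of the union of these discs.

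For small $c$, (2) shows that every component has diameter at most $1/2$. Using (2) again, the radii in the component of $U$ sum to at most $\varepsilon_U/4$. This component therefore has diameter at most $\varepsilon_U/2$ and boundary length at most $2$. Its boundary is at distance at least $e^{-2}\eta_{z_U}$ from $\Sigma_\chi$. Integrating over the boundary gives
$$(H-z_U)^k\Pi_U=\frac1{2\pi i}\oint(s-z_U)^kR(s)\,ds.$$
Now (3) gives (5), since a spare factor $e^{-r\lambda_\chi/4}$ absorbs all powers of $\lambda_\chi$.

*For the grouping into single points, (5) holds with $C'$ depending also on $\chi$.* To see this, note that two zeros of the same denominator in (4) differ by $\xi-\xi'\pm\mu$, where $\xi,\xi'$ are roots of $q_\chi$ and $\mu\in\mathsf M$. The set $\mathsf M$ is locally finite. So all nonzero differences have modulus at least $2\delta_\chi$ for some $\delta_\chi\in(0,1]$.

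Compute the Laurent coefficients at $z$ term by term in (4). Only terms whose denominator vanishes at $z$ contribute to the polar part. For these use the circle $|s-z|=\delta_\chi$, on which the termwise estimates above hold with $\delta=\delta_\chi$. Since only $k<d$ matters, (5) follows.

Choose $C_0$ so that $T\ge\log\kappa_1+2$.

### 3.4. Proof of (a)

The operator $e^{tZ}$ is unitary on every $\mathcal A_{\pm r}$ and commutes with $H$ and $\Pi_U$. So we may take $Z=0$.

Denote the inner sum in (a) by $e^{tH}\Pi_U$. It equals $e^{tz_U}\sum_k\frac{t^k}{k!}(H-z_U)^k\Pi_U$. By (5), for $t\ge T$ its norm is at most
$$C'e^te^{-2|\Re z_U|}e^{-r\lambda_\chi/4}.$$
This is summable over $U$ by (2), and then over $\chi$ by Weyl's law for $\Delta$.

It remains to identify the sum on $u,v\in\mathcal P_\chi$, since distinct characters do not interact. By the spectral theorem,
$$\langle e^{tH}u,v\rangle=\frac1{2\pi i}\int_{\Re s=1}\frac{e^{ts}}{(s-2)^{d+2}}\langle R(s)(H-2)^{d+2}u,v\rangle\,ds.$$
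In $\Re s<2$ the integrand has the same residues as $e^{ts}\langle R(s)u,v\rangle$.

By (2), there are lines $\Re s=-\sigma_j$, with $\sigma_j\in[j,j+1]$, at distance at least $c_\chi j^{-b}$ from $\Sigma_\chi$. For large $j$ they split no group. By (3) we may move the contour to such a line. The integral over it is $O_{u,v}(j^C\kappa^je^{-tj})$, which tends to zero. This proves (a).

The same argument proves the expansion for single points on each fixed $\mathcal P_\chi$.

### 3.5. Proof of (b) and (c)

Use either grouping. On $E_U$ put
$$|\phi|_U^2=\sum_{k\ge0}\varepsilon_U^{-2k}\|(H-z_U)^k\phi\|_{-r}^2.$$
This is finite by (5). Let $F_U$ be the completion. It embeds in $\mathcal A_{-r}$, because $H$ with its maximal domain is closed there. On $F_U$ we have $\|H-z_U\|\le\varepsilon_U$ and $\prod_{z\in U}(H-z)^d=0$.

Let $\mathcal H$ be the Hilbert sum of the $F_U$, with norm
$$\|(\phi_U)\|^2=\sum_{\chi,U}\lambda_\chi^b\,e^{|\Re z_U|}\,|\phi_U|_U^2.$$
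Write $\phi_\chi$ for the part of $\phi$ belonging to $\chi$. By Cauchy–Schwarz and (2), the groups of that character satisfy
$$\sum_Ue^{|\Re z_U|/4}|\phi_U|_U\le C\|\phi_\chi\|.\tag{6}$$
Distinct characters are orthogonal in $\mathcal A_{-r}$. So the map $(\phi_U)\mapsto\sum\phi_U$ is bounded from $\mathcal H$ to $\mathcal A_{-r}$.

This map is injective. If $\sum\phi_U=0$, then $\sum_U\langle H^k\phi_U,v\rangle=0$ for all $k$ and all $v\in\mathcal P_\chi$. By (6) and Lemma 1, every $\phi_U$ vanishes. We may therefore regard $\mathcal H$ as a subspace of $\mathcal A_{-r}$.

By (5), for $t\ge T$,
$$|e^{tH}\Pi_Uu|_U\le2C'e^te^{-2|\Re z_U|}e^{-r\lambda_\chi/4}\|u_\chi\|_r.\tag{7}$$
With §3.4, this shows that $e^{tX}\mathcal P\subset\mathcal H$. When $C'$ is independent of $\chi$, it also shows that $e^{TX}:\mathcal A_r\to\mathcal H$ is bounded.

For density, let $\psi\in\mathcal H$ be orthogonal to $e^{TX}\mathcal P=e^{TH}\mathcal P$. Then $\sum_U(H^ke^{TH}\Pi_Uu,\psi_U)_{\mathcal H}=0$ for all $k$ and all $u\in\mathcal P_\chi$. By (7) and Lemma 1, $\psi_U$ is orthogonal to $e^{TH}E_U=E_U$. Hence $\psi=0$.

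Finally, $e^{tZ}$ preserves $|\cdot|_U$, and $E_U$ is spanned by eigenvectors of $Z$. Thus $S=\bigoplus(z_U+Z)$ and $N=\bigoplus(H-z_U)$ have the stated properties. By §3.4, $e^{t(S+N)}e^{TX}u=e^{(t+T)X}u$ for $t\ge0$. For single points $N^d=0$.

### 3.6. Proof of (d)

Drop $\chi$ from the notation. If $[H,Y]=\beta Y$, then $R(s)Y=YR(s-\beta)$, so $YE_z\subset E_{z+\beta}$.

If $q(z)\ne0$, then $q(H)$ is invertible on $E_z$. Lemma 3 then gives $E_z=\sum_iY_iE_{z+\alpha_i}$. Since $E_z=0$ for $\Re z>0$, induction shows that $U(\mathfrak n^-)\otimes B\to\bigoplus_zE_z$ is onto. The basis $Y_1^{k_1}\cdots Y_b^{k_b}$ identifies $U(\mathfrak n^-)$ with $c_{00}(\mathbb N^b)$, and $\operatorname{ad}H$ with $-A_\alpha$.

Under the extra hypothesis, $E_{\xi+\alpha_i}=0$ for every root $\xi$. Thus $\mathfrak n^+B=0$, and $q(H)B=0$ by Lemma 3. The space $U(\mathfrak n^-)\otimes B$ is then the $\mathfrak g$-module induced from $B$, and our map is a module map.

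By the hypothesis, $1\otimes B$ is the sum of the generalized eigenspaces of $H$ for roots of $q$. It is therefore $\mathcal Z$-invariant. It maps injectively, so $\mathcal Z$ acts by $\chi$ on it, and hence on the whole module.

Suppose the kernel is nonzero. Take an $H$-eigenvector in it whose eigenvalue $z$ has maximal real part. The $D_i$ kill this vector, so $q(z)=0$. It then lies in $1\otimes B$, a contradiction. This completes the proof of Theorem A. ∎

## 4. Proof of Theorem B and Corollary C

Unless stated otherwise, constants may depend on $\mathcal N,\mathcal E,r,\tau$, but not on $f,j,\ell$. We write $(a)_k=a(a+1)\cdots(a+k-1)$.

### 4.1. Reduction to Jacobi matrices

On the frame bundle, take horizontal fields $X,X_1,\dots,X_n$ and rotations $R_1,\dots,R_n$ with $[X,X_i]=R_i$ and $[X,R_i]=X_i$. On $S\mathcal N$, the vertical Laplacian is $L=-\sum R_i^2$ and the Sasaki Laplacian is $\Delta=L-X^2-\sum X_i^2$. The Casimir operator $\Delta-2L$ commutes with $X$ and $L$. The bracket relations give
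$$[X,[X,L]]=2(\Delta+X^2).$$

Fibrewise harmonics of degree $k$ are identified with trace-free symmetric $k$-tensors; we use their $L^2(S\mathcal N)$ norm. On them $L=k(k+n-1)$ and $\Delta-L=\nabla^*\nabla$. Also $X=X_++X_-$, where $X_\pm$ changes the degree by $\pm1$. We have $X_+^*=-X_-$, and $X_-$ is a nonzero multiple of the divergence. The degree-preserving part of the last identity is
$$-(2k+n+1)X_-X_++(2k+n-3)X_+X_-=\Delta\quad\text{in degree }k.\tag{8}$$
This is a form of the Pestov identity; compare [PSU].

Let $f\in\mathcal T_m$ be a basis tensor. Then $\Delta f=(h^2-\nu^2)f$ and $f$ is nonconstant, so $h^2-\nu^2\ge c>0$. We also have
$$0\le\Re\nu\le n/2.\tag{9}$$
For $m=0$ this is clear. For $m\ge1$, integration by parts gives $\int\nabla_af_{bI}\,\overline{\nabla^bf^{aI}}=(m+n-1)\int|f|^2$. Hence $\nabla^*\nabla\ge m+n-1$ on $\mathcal T_m$, which is the Bochner bound of [DFG] and implies (9).

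Put
$$\omega_j=\sqrt{(h+j)^2-\nu^2},\qquad a_j^2=\frac{(j+1)(j+2h-1)}{(2j+2h-1)(2j+2h+1)}\,\omega_j^2,\qquad a_j>0.$$
For $j=0$ this means $a_0^2=\omega_0^2/(2h+1)$. Set $a_{-1}=0$. Direct calculation gives
$$(2j+2h+1)a_j^2-(2j+2h-3)a_{j-1}^2=h^2-\nu^2+2j(j+2h-1).$$
The right side is the eigenvalue of $\Delta$ on $X_+^jf$. By (8) and induction, $X_-X_+^{j+1}f=-a_j^2X_+^jf$. So the vectors $f_j=X_+^jf/(a_0\cdots a_{j-1})$ have norm one and degree $m+j$, and
$$Xf_j=a_jf_{j+1}-a_{j-1}f_{j-1}.$$

Chains from different $f$ are orthogonal, as one sees by applying $X_-$. Together with the constants they span $\mathcal P$. Indeed, each joint eigenspace of $\Delta$ and $L$ is finite-dimensional. It is the sum of its intersection with $\ker X_-$ and the image under $X_+$ of a joint eigenspace of lower degree.

### 4.2. The spectral measure

We have $f_j=p_j(X)f$, where $p_j=P_j/(a_0\cdots a_{j-1})$ and
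$$P_0=1,\qquad P_{j+1}=zP_j+a_{j-1}^2P_{j-1}.$$
Let $p_j(z;\mu)$ be obtained by replacing $\nu$ by $\mu$ in $P_j$, keeping the denominator fixed. It is an even polynomial in $\mu$.

Up to normalization and the substitution $z=2ix$, this is the recurrence of the continuous Hahn polynomials with parameters $(h-\nu)/2$ and $(h+\nu)/2$, each taken twice. We use two standard facts about them [KLS, §9.4].

First, the $p_j$ are orthonormal on $i\mathbb R$ for the probability measure $W(z)\,dz/2\pi i$, where
$$W(z)=\frac{\Gamma(2h)}{2\Gamma(h)^2\Gamma(h+\nu)\Gamma(h-\nu)}\prod_{\epsilon,\epsilon'=\pm1}\Gamma\Bigl(\frac{h+\epsilon\nu+\epsilon'z}2\Bigr).$$

Second, $P_j$ is the monic multiple of ${}_3F_2\bigl(-j,\,j+2h-1,\,\frac{z+h-\nu}2;\ h,\,h-\nu;\ 1\bigr)$. Evaluating this terminating series gives
$$p_j(-h+\mu-2\ell;\mu)=\frac{(-1)^j\sqrt{d_j}}{\omega_0\cdots\omega_{j-1}}\sum_{k\le\min(j,\ell)}g_{jk}\frac{\ell!}{(\ell-k)!}(h-\mu+k)_{j-k}.\tag{10}$$
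Here $g_{jk}=\binom jk(j+2h-1)_k/(h)_k\ge0$, and $d_j$ is the dimension of the spherical harmonics of degree $j$ on $S^{2h}$.

The weight decays exponentially on $i\mathbb R$. It is therefore determined by its moments and is the spectral measure of $f$. Moreover, polynomials are dense in its $L^2$ space, so the closed span of the $f_j$ is invariant under the flow.

Let $\mathcal F$ be the span of the functions $z^ke^{tz}$ with $k\in\mathbb N$ and $t>0$. For $F\in\mathcal F$,
$$\langle F(X)f,f_j\rangle=\frac{(-1)^j}{2\pi i}\int_{i\mathbb R}Fp_jW\,dz=(-1)^j\sum_{\Re z<0}\operatorname{Res}_z(Fp_jW).\tag{11}$$
The contour shift is justified by the reflection and Stirling formulas. For fixed $f$, they give $W(z)=O((1+|z|)^Ce^{-\pi|\Im z|})$ on $\Re z\le0$, at a fixed distance from the poles.

Since $\Re\nu<h$, the poles of $W$ in $\Re z<0$ are exactly the $z^\pm_\ell$, counted with multiplicity. For $\nu\notin\mathbb Z$ their residues are $c_\ell(\pm\nu)$, where
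$$c_\ell(\mu)=\frac{\Gamma(2h)}{\Gamma(h)^2}\,\mathrm B(h,\mu)\,\frac{(h)_\ell}{\ell!}\,\frac{(h-\mu)_\ell}{(1-\mu)_\ell}$$
and $\mathrm B$ is the beta function.

**Proof of Corollary C.** The resolvent of $X$ continues meromorphically as a map $C^\infty\to\mathcal D'$; see [DFG]. Its polar part at $z_0$ is $\sum_k(X-z_0)^k\Pi/(s-z_0)^{k+1}$, where $\Pi$ is the finite-rank projector onto the generalized resonant states. Since $\mathcal P$ is dense in $C^\infty$, the ranks of these coefficients can be computed on $\mathcal P\times\mathcal P$.

The constants contribute a simple pole at $0$. Continuing the Cauchy integral of the spectral measure across $i\mathbb R$ shows that $\langle(s-X)^{-1}f_i,f_j\rangle$ has the same polar parts as $(-1)^jp_ip_jW$ in $\Re s\le0$. The $p_j$ span all polynomials. So a simple pole of $W$ contributes one to the rank of $\Pi$. A double pole contributes two to the rank of $\Pi$ and one to the rank of $(X-z_0)\Pi$. Double poles occur exactly at the $z_\ell^-$ when $\nu\in\mathbb Z$, and there are no higher poles. ∎

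### 4.3. The transform and its estimates

Put $w_\ell=2^h(h)_\ell/\ell!$. For an entire function $F$ define the sequence $y(F)$ by
$$y^+_\ell(F)=w_\ell F(z^+_\ell),\qquad y_\ell^-(F)=\begin{cases}w_\ell F(z^-_\ell),&f\notin\mathcal E,\\ w_{\ell+p}\,F[z_\ell^-,z^+_{\ell+p}],&f\in\mathcal E.\end{cases}$$
Here $F[\cdot,\cdot]$ is the divided difference, a device used in [F] at $\nu=0$. The rule $(zF)[z',z'']=z'F[z',z'']+F(z'')$ gives
$$y(zF)=\mathbf Xy(F),\qquad y(e^{tz}F)=e^{t\mathbf X}y(F).\tag{12}$$
By a *block* we mean a pair $e^-_{f,\ell},e^+_{f,\ell+p}$ with $f\in\mathcal E$, or a single unpaired basis vector.

**Lemma 5.** *If $\sinh\rho\,\sinh\tau=1$, then $\|y(e^{\tau z}p_j)\|\le C(j+h+1)^Ce^{\rho(j+h)}$.*

*Proof.* Let $\mu$ lie within distance $1$ of $\nu$ or $-\nu$. By (9), both $h+i$ and $|h+i-\mu|$ are at most $\omega_i+n+1$. Also $\omega_i^2\ge\omega_0^2+i^2\ge c(i+1)^2$. Therefore
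$$(h)_k\,|(h-\mu+k)_{j-k}|\le C(j+1)^C\omega_0\cdots\omega_{j-1}.$$
Since $\coth\tau=\cosh\rho$, the binomial series gives
$$\sum_{\ell\ge k}w_\ell e^{-\tau(h+2\ell)}\frac{\ell!}{(\ell-k)!\,(h)_k}=\sinh^h\!\rho\,\Bigl(\frac{\cosh\rho-1}2\Bigr)^k.$$
Inserting both facts in (10), we obtain
$$\sum_\ell w_\ell e^{-\tau(h+2\ell)}\sup_\mu|p_j(-h+\mu-2\ell;\mu)|\le C(j+1)^C\sqrt{d_j}\,\sinh^h\!\rho\;G_j(\cosh\rho).\tag{13}$$
Here $G_j(x)=\sum_kg_{jk}(\frac{x-1}2)^k$ is the zonal harmonic on $S^{2h}$ with $G_j(1)=1$.

Consider the trigonometric polynomial $d_jG_j(\cos\theta)^2\sin^{2h-1}\theta$, of degree $2j+2h-1$. Its integral over $[0,\pi]$ is $\int_0^\pi\sin^{2h-1}\theta\,d\theta\le\pi$. So all its Fourier coefficients have modulus at most one. Evaluating at $\theta=i\rho$ yields
$$d_jG_j(\cosh\rho)^2\sinh^{2h}\rho\le\sinh\rho\,\frac{e^{(2j+2h-1)\rho}}{1-e^{-\rho}}\le e^{2(j+h)\rho}.$$
With (13) at $\mu=\pm\nu$, this bounds all coordinates except the divided differences.

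For these, replace $\nu$ by $\mu$ both in the nodes and in $p_j(z;\mu)$. The divided difference is then entire in $\mu$. On the circle $|\mu-p|=1/4$ its two nodes are at distance $1/2$. The maximum principle bounds it by twice the sum of the suprema of the values at the nodes. These are controlled by (13), because $2^{-p}\le w_{\ell+p}/w_\ell\le(h+1)^p$ and $p\le n$. ∎

Set $\delta_f=1$ for $f\in\mathcal E$, and $\delta_f=\min(1,\operatorname{dist}(\nu,\mathbb Z))$ otherwise.

**Lemma 6.** *The sum of the residues of $F\tilde FW$ in $\Re z<0$ is, block by block, $\beta(y(F),y(\tilde F))$ for a block-diagonal bilinear form $\beta$. Each block of $\beta$ is nondegenerate and has norm at most $C(h+\ell+1)^C/\delta_f$.*

*Proof.* For $|\Re\mu|\le n$ and $\delta=\min(1,\operatorname{dist}(\mu,\mathbb Z))$, we claim that
$$|c_\ell(\mu)|\le C(h+\ell+1)^C\,w_\ell^2/\delta.\tag{14}$$
Stirling's formula gives $\Gamma(2h)/\Gamma(h)^2\le C4^h\sqrt h$. Next,
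$$\mathrm B(h,\mu)\frac{(h-\mu)_\ell}{(1-\mu)_\ell}=\mathrm B(h,\mu+n+1)\prod_{i=0}^n\Bigl(1+\frac h{\mu+i}\Bigr)\prod_{i=1}^\ell\Bigl(1+\frac{h-1}{i-\mu}\Bigr).$$
The first factor has modulus at most $\mathrm B(h,1)\le2$. The factors with $i>n$ contribute at most
$$\prod_{i=1}^\ell\Bigl(1+\frac{|h-1|}i\Bigr)\le(2\ell+1)\frac{(h)_\ell}{\ell!}.$$
At most $2n+1$ factors remain, and at most one of them has a denominator of modulus less than $1/2$. This proves (14), and hence the bound for $f\notin\mathcal E$.

Now let $f\in\mathcal E$, $z'=z_\ell^-$ and $z''=z^+_{\ell+p}$. The residues of $\Phi W$ at this pair sum to $M_0\Phi(z'')+M_1\Phi[z',z'']$, where
$$M_k=\frac1{2\pi i}\oint_{|z+h+2\ell+p|=1/2}(z-z'')^kW(z)\,dz.$$
Replace $\nu$ by $\mu$ with $|\mu-p|\le1/4$. No pole meets the contour, so the $M_k$ are holomorphic in $\mu$. On $|\mu-p|=1/4$ we have
$$M_0=c_{\ell+p}(\mu)+c_\ell(-\mu),\qquad M_1=2(p-\mu)c_\ell(-\mu).$$
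By (14) and the maximum principle, $|M_k|\le C(h+\ell+1)^Cw_{\ell+p}^2$. The Leibniz rule for divided differences, applied to $\Phi=F\tilde F$, now bounds the block. For the unpaired indices $\ell<p$, the function $c_\ell(\mu)$ is holomorphic on the same disc, and the same argument applies.

Finally, $W$ has poles of the full stated multiplicities. So the residue pairing on each block is nondegenerate. ∎

### 4.4. Proof of Theorem B(a) and (b)

Define $\mathbb T1=1$. For $F\in\mathcal F$, define $\mathbb T(F(X)f)=y(F)$ in the summand of $\mathcal K$ belonging to $f$. This is well defined because $W>0$ on $i\mathbb R$. It intertwines the semigroups by (12), and it is injective by (11).

To prove density, suppose $\psi$ is orthogonal to all the vectors $y(z^ke^{\tau z})=\mathbf X^ky(e^{\tau z})$. The blocks of $y(e^{\tau z})$ decay exponentially, so Lemma 1 gives orthogonality on each block separately. By Hermite interpolation, the components of these vectors span each block. Hence $\psi=0$ in this summand. This proves (a).

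Now suppose $\sinh r\sinh\tau>1$, so that $\rho<r$ in Lemma 5. We have $\|f_j\|_{\mathcal V_r}=e^{r(m+j)}$. Lemma 5 and Cauchy–Schwarz therefore bound $J_\tau$ uniformly on each chain. Distinct chains are orthogonal and have orthogonal images, so $J_\tau$ is bounded.

Put $I_\tau1=1$. For $\psi$ in the summand of $f$, put
$$I_\tau\psi=\sum_j(-1)^j\beta\bigl(\psi,y(e^{\tau z}p_j)\bigr)f_j.$$
By (11), $I_\tau\mathbb T=e^{\tau X}$.

Choose $\tau_1<\tau$ and $\rho_1<r$ with $\sinh\rho_1\sinh\tau_1=1$. By (12), $y(e^{\tau z}p_j)=e^{(\tau-\tau_1)\mathbf X}y(e^{\tau_1z}p_j)$. On a block of index $\ell$, this exponential has norm $O(e^{-(\tau-\tau_1)(h+2\ell)})$. With $\eta=(\tau-\tau_1)/2$, Lemmas 5 and 6 give
$$|\langle I_\tau\psi,f_j\rangle|\le C\delta_f^{-1}e^{-\eta m}(j+h+1)^Ce^{\rho_1(j+h)}\|\psi\|.$$
Thus $I_\tau$ is bounded into $\mathcal V_{-r}$ on each summand. The bound is uniform when $\mathcal E$ is tame.

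Identity (1) now follows by continuity. It holds on each chain even without tameness, which shows that $J_\tau$ is always injective.

If $I_\tau\psi=0$, then $\beta(\psi,\mathbf X^ky(e^{\tau z}))=0$ for every $k$ and every $f$. Lemma 1 and the nondegeneracy of $\beta$ give $\psi=0$. This proves (b).

### 4.5. Proof of Theorem B(c), and optimality

Fix $f\in\mathcal T_0$ with $\nu=i\lambda$ and $\lambda>1$. Constants may now depend on $f$. Assume that (1) holds with bounded operators.

The Riesz projector of $\mathbf X$ at $z^+_\ell$ is orthogonal, because all paired blocks have spectrum in $|\Im z|\le1/8$. Apply (1) to $f_j$ and pair with $f_j$. Taking the residue of the Laplace transform at $z_\ell^+$ gives
$$|e^{2\tau z^+_\ell}c_\ell(\nu)\,p_j(z^+_\ell)^2|\le Ce^{2rj}\quad\text{for all }j,\ell.\tag{15}$$
By Stirling's formula, $|c_\ell(\nu)|\ge c(1+\ell)^{-C}$. Hence
$$|p_j(z_\ell^+)|\le C(1+\ell)^Ce^{rj+2\tau\ell}.$$

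On the other hand, $|(h-\nu)_j|=\omega_0\cdots\omega_{j-1}$. So (10) and the binomial series give, for $0<s<1$,
$$\Bigl|\sum_\ell\frac{(h-\nu)_\ell}{\ell!}s^\ell p_j(z_\ell^+)\Bigr|=\sqrt{d_j}\,(1-s)^{-h}\,G_j\Bigl(\frac{1+s}{1-s}\Bigr).$$
Take $s=e^{-2\tau_1}$ with $\tau_1>\tau$. It follows that $G_j(\coth\tau_1)\le Ce^{rj}$.

The Gegenbauer polynomials satisfy $G_j(\cosh\rho)^{1/j}\to e^\rho$ for $\rho>0$. Hence $\coth\tau_1\le\cosh r$. Letting $\tau_1\downarrow\tau$ gives $\sinh r\sinh\tau\ge1$. This proves (c). ∎

Estimate (15) also holds whenever the terms of the resonance expansion at time $2\tau$ are uniformly bounded forms on a space in which $\|f_j\|\le Ce^{rj}$. This has two consequences.

1. In a Sobolev space, that bound on $f_j$ holds for every $r>0$. By the uniform boundedness principle, there is no time at which the expansion converges for all pairs of functions in a given Sobolev space.
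2. For the geodesic flow of a surface, $\|f_j\|_{\mathcal A_r}\le Ce^{Crj}$. The resonances of the character of $f$ are at least $1$ apart, so its groups in Theorem A are single points. Theorem A(a) therefore forces $\sinh(Cr)\sinh(T/2)\ge1$. Thus $T$ must grow at least like $\log(1/r)$ as $r\to0$.
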